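# Regular induced subgraphs beyond the Ramsey bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is $c>0$ such that every graph with $n$ nodes ($n$ large) has, for every $k\le(\log n)^{1+c}$, a regular induced subgraph with exactly $k$ nodes. This gives the conjecture of Erdős, Fajtlowicz and Staton with a power of $\log n$ to spare.

## §0 Introduction

Let $Rm(G)$ be the largest order of a complete or edgeless induced subgraph of $G$. A graph with $Rm(G)=O(\log n)$ is expected to have as varied a supply of induced subgraphs as a random graph. Shelah [Sh], settling a conjecture of Erdős and Rényi, showed that it has $2^{\Omega(n)}$ non-isomorphic ones. Prömel and Rödl [PR] showed that all graphs on $\Omega(\log n)$ nodes occur. Kwan, Sah, Sauermann and Sawhney [KSSS] showed that the number of edges can be prescribed.

Here we prescribe all the degrees at once. Let $f(n)$ be the largest $k$ such that every graph with $n$ nodes has a regular induced subgraph with at least $k$ nodes. Erdős, Fajtlowicz and Staton (see [Er], [FMRS]) conjectured

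$(*)$ $\quad f(n)/\log n\to\infty$.

The lower bound in the literature is $f(n)=\Omega(\log n)$, from Ramsey's theorem. Dyson and McKay [DM] list $(*)$ as open. Improving bounds of Bollobás and of Alon, Krivelevich and Sudakov [AKS], they prove $f(n)=O(\sqrt n)$. We prove

$(**)$ $\quad f(n)\ge(\log n)^{1+c}$, and every order up to $(\log n)^{1+c}$ occurs.

The obstacle is arithmetic. If adjacency is an inner product modulo 2, the degrees satisfy many congruences. Using the polynomial Freiman–Ruzsa theorem of Gowers, Green, Manners and Tao, we show, with polynomial losses, that this is essentially the only obstacle. When it is absent we correct the degrees of a random set. When it is present everywhere we count by a Fourier integral.

Several ideas are borrowed.

- Statement $(*)_1$ is a form of the richness lemma of [PR] and [KS], and $(*)_7$ is a density argument as in [AKS].
- Ben-Sasson and Ron-Zewi [BR] first used Freiman–Ruzsa bounds to show that bipartite Ramsey graphs of low rank are pseudorandom.
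- Statement $(*)_3$ combines the "endgame" of [GGMT1] with conditioning to remove correlations, as in [RT].
- The kernels in Stage D follow the density-restoring partitions of [GPW].
- The integral in Stage F goes back to [MW].

## §1

**1.1 Notation.** Logarithms are to base 2. $A(x,y)$ is 1 if $x,y$ are adjacent and 0 otherwise. For tuples, $e(Y,Y')=\sum_{i,j}A(y_i,y'_j)$. We write $\|x\|$ for the distance from $x$ to $\mathbb Z$. For a vector it is the maximum over the coordinates, and "within" is also meant coordinatewise.

A *family* is a non-empty set $F\subseteq V^t$ with the uniform distribution. Its *length* is $t$ and its *density* is $|F|/|V|^t$. Its *$u$-marginals are at most $C$* if any $i\le u$ coordinates take any given values with probability at most $C|V|^{-i}$.

Ent is Shannon entropy and $I$ is mutual information. The *deficiency* of a random $Y\in V^t$ is $t\log|V|-\mathrm{Ent}(Y)$. It is superadditive over disjoint sets of coordinates. It also bounds $\sum_i\mathrm{Ent}(Z_i)-\mathrm{Ent}(Z_1,Z_2,\dots)$ when the $Z_i$ are functions of disjoint sets of coordinates. In particular:

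$(\dagger)$ if $\sum_i g(y_i)$ is constant, then every subsum has entropy at most the deficiency.

**1.2 Definition.** $N_k$ is the least $n$ such that every graph with $n$ nodes has a regular induced subgraph with exactly $k$ nodes.

**1.3 Theorem.** *There is $c>0$ such that $N_k\le 2^{k^{1-c}}$ for all large $k$.*

**1.4 Remark.** 1) This implies $(**)$, bounded $k$ being covered by Ramsey's theorem.

2) We do not compute $c$, and we do not decide whether $N_k$ is polynomial in $k$.

3) We quote three results. Let $d[X;Y]=\mathrm{Ent}(X'-Y')-\frac12\mathrm{Ent}(X)-\frac12\mathrm{Ent}(Y)$, where $X',Y'$ are independent copies of $X,Y$.

(a) [ES] A graph with $m$ nodes and edge density at most $x$, where $1/\log m\le x\le1/2$, has $Rm=\Omega\big(\log m/(x\log(1/x))\big)$.

(b) [GGMT1, Appendix A] If $Z=X+Y$, the average over $Z$ of $d[X|Z;\,Y|Z]$ is at most $3I(X;Y)+2\mathrm{Ent}(Z)-\mathrm{Ent}(X)-\mathrm{Ent}(Y)$.

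(c) [GGMT2, Theorem 1.3] For random elements $X,Y$ of $\mathbb F_q^D$, $q$ prime, there is a subspace $H$ whose uniform distribution is at distance $O(q^3d[X;Y])$ from $X$. Hence $\mathrm{Ent}(X\bmod H)$ and $\big|\log|H|-\mathrm{Ent}(X)\big|$ are $O(q^3d[X;Y])$.

*Proof of 1.3.*

### Stage A: a rich subgraph

Suppose the theorem fails. Then there is a sequence of graphs $G_0$, with $n_0$ nodes and no regular induced subgraph of order $k$, where $k\to\infty$ and $k^{1-o(1)}\le\log n_0\le k$. Asymptotic notation refers to this sequence. Note that $Rm(G_0)<k$. Let
$$K=\lceil k/\log n_0+\log k\rceil^2=k^{o(1)},\qquad \rho=1/K,\qquad\delta=1/(20K),\qquad\varepsilon=\delta/(8K).$$
A node *splits* a set $W$ if it has between $\rho|W|$ and $(1-\rho)|W|$ neighbours in $W$.

$(*)_1$ Some induced subgraph $G$, with $n\ge\sqrt{n_0}$ nodes, has the following property. Call a set of its nodes *large* if it has at least $n^{1-2\delta}$ elements. Then the nodes that fail to split a large set never form a large set.

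[Why? Otherwise, starting from the set $V_0$ of all nodes, we find for $i\le2K$ sets $W_i,V_i\subseteq V_{i-1}$ of size at least $\frac12|V_{i-1}|^{1-2\delta}\ge\sqrt{n_0}$ such that the nodes of $V_i$ all have too few, or all have too many, neighbours in $W_i$. By symmetry, say the former happens $K$ times.

Choose $\lfloor n_0^{1/5}\rfloor$ nodes independently, each from a random one of these $K$ sets $W_i$. Two of them are adjacent with probability at most $2\rho$. With positive probability they are distinct and have edge density at most $4\rho$, contradicting 1.4(3)(a).]

From now on we work in $G$. Let $\ell=\log n$, so $\ell\le k\le K\ell$, and let
$$\xi=2^{-\ell^{0.05}},\qquad \nu=2^{-\ell^{0.04}}.$$

- A number is *moderate* if it is at most $K^{O(1)}$. It is then $\ell^{o(1)}$.
- A *fair fraction* is one of size at least $2^{-K^{O(1)}}$.
- *Almost all* means all but a fraction $\xi^{\Omega(1)}$.

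What holds for almost all elements of a set still does so inside a fair fraction of it. If $1/x$ is moderate, then $n^{-x}\le2^{-\ell^{1-o(1)}}$.

$(*)_2$ Let $q\ge2$ and $|U|\ge2n^{1-2\delta}$, and let $w$ be a node. The nodes $w'$ for which $A(\cdot,w')-A(\cdot,w)$ is constant mod $q$ on all but $\rho|U|/3$ nodes of $U$ do not form a large set.

[Why? They fail to split the larger of the two parts into which $w$ divides $U$.]

### Stage B: congruences force low rank

In this stage $q$ is a moderate prime.

$(*)_3$ Let $X=(X_1,\dots,X_N)$ be random vectors over $\mathbb F_q$, with any joint law. Suppose $\mathrm{Ent}(aX)\le h$ for all $a\in\mathbb F_q^N$, where $aX=\sum a_iX_i$. For every $J\ge1$ there are a function $Z$ of $X$ with $\mathrm{Ent}(Z)\le Jh$, and subspaces $H_Z$, such that for all $i$
$$\mathrm{Ent}(X_i\bmod H_Z\mid Z)\le\Delta,\qquad \mathbb E\log|H_Z|\le\max_a\mathrm{Ent}(aX)+\Delta,$$
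where $\Delta=O(q^3h/J)$.

[Why? Let $a,b,a_1,a_2,\dots$ be independent and uniform. Let $h_j$ be the expectation of $\mathrm{Ent}(aX\mid a_1X,\dots,a_jX)$. Then $h_j-h_{j+1}$ is the expectation of $I(aX;bX\mid a_1X,\dots,a_jX)$. Choose $1\le j\le J$ with $h_{j-1}-h_{j+1}\le2h/J$, and let $Z=(a_1X,\dots,a_jX)$.

Given the first $j-1$ of these forms, apply 1.4(3)(b) to $bX$ and $(a_j-b)X$. The vectors $b$, $a_j-b$, $a_j$ are uniform and pairwise independent. So the expected distance between the two variables, given $Z$, is at most $6h/J$. By 1.4(3)(c) there are subspaces $H_Z$, depending also on $b,a_1,\dots,a_j$, for which $\mathrm{Ent}(bX\bmod H_Z\mid Z)$ and $\big|\mathbb E\log|H_Z|-\mathrm{Ent}(bX\mid Z)\big|$ have expectation $O(q^3h/J)$. Next,
$$\mathrm{Ent}(aX\bmod H_Z\mid Z)\le\mathrm{Ent}(bX\bmod H_Z\mid Z)+I(aX;(b-a)X\mid Z),$$
and the last term has expectation at most $2h/J$. Fix $b,a_1,\dots,a_j$ for which these bounds hold up to a constant, on average over $a$. Finally use $X_i=(a+e_i)X-aX$.]

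$(*)_4$ Let $r\ge1$ be moderate, and let $t$ be moderate and at least a suitable fixed power of $qrK$. Let $B:\Omega\times V\to\mathbb F_q$, where $V$ is a set of nodes and $\Omega$ is finite. Suppose $F\subseteq V^t$ has density at least $n^{-r}$, and for some function $b$ we have $\sum_iB(\omega,y_i)=b(\omega)$ for almost all $(\omega,Y)\in\Omega\times F$.

Then there are $W\subseteq V$ of density at least $n^{-\varepsilon/2}$ and nodes $w_1,\dots,w_D$, with $D\le7qr\ell$, such that each $B(\cdot,w)$, $w\in W$, agrees on almost all of $\Omega$ with a linear combination of the $B(\cdot,w_i)$.

[Why? Let $x$, a fixed positive power of $\xi$, bound the exceptional fraction. Sample $\lfloor1/(10x)\rfloor$ points of $\Omega$, and let $g(y)$ be the restriction of $B(\cdot,y)$ to them. With probability at least $4/5$, the sum $\sum g(y_i)$ is constant on half of $F$.

There are at most $2^{\ell^3}$ linear identities involving at most $7qr\ell+1$ of the functions $B(\cdot,y)$. So with probability $1-o(1)$, each one that holds on the sample fails on at most a fraction $\sqrt x$ of $\Omega$. Fix a sample with both properties. It suffices to find a dense enough $W$ with $g(W)$ inside a coset of a subspace of dimension at most $6qr\ell$.

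Let $Y$ be uniform on that half of $F$, and let $X_i=g(y_i)$. Grouping equal coefficients and using $(\dagger)$, we may apply $(*)_3$ with $h=qr\ell$ and $J=\lfloor\sqrt t\rfloor$. Given $Z$, the average deficiency of $Y$ is at most $2Jh$, so that of some $y_i$ is at most $2h/J$. Given also $X_i\bmod H_Z$, it is at most $2h/J+\Delta\le\varepsilon\ell/6$. Moreover $\mathbb E\log|H_Z|\le2h$. Markov's inequality gives a value of $Z$ and a coset whose preimage is as required.]

$(*)_5$ Let $g:U\to\mathbb F_q^D$, where $D\le R\ell$ and $R\ge1$ is moderate. There are $U'\subseteq U$ with $|U'|\ge n^{-\delta/4}|U|$ and a subspace $H$, one of whose cosets contains $g(U')$, with the following property. For every $\eta\in(0,1)$ there is $t=(qRK/\eta)^{O(1)}$ such that a sum of $t$ independent samples $g(u)$, $u\in U'$, takes each value with probability at most $n^\eta/|H|$.

By Parseval's identity, if $\lambda$ is the law of $g(u)$ translated into $H$, it follows that
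$$\sum_{\chi\in\hat H}|\hat\lambda(\chi)|^{2t}\le n^\eta.$$

[Why? Let $\gamma=\delta/(4R\log q)$. Choose a coset of a subspace $H$, with preimage $U'$, maximizing $|U'||H|^{-\gamma}$. Then $U'$ is big enough, and a coset of any $H'\le H$ receives at most a fraction $[H:H']^{-\gamma}$ of $U'$. Translate so that $g(U')\subseteq H$, and let $h=\log|H|$.

Let $J$ be a high fixed power of $qRK/\eta$, rounded up, and let $t=J^6$. Let $Y\in(U')^t$ be uniform subject to $\sum g(y_i)$ taking its most likely value, and let $X_i=g(y_i)$. The deficiency of $Y$ is at most $h$. We must show that it is at least $h-\eta\ell$.

Apply $(*)_3$ to $X=(X_i)_{i\le J^2}$. As above, some $y_i$ has average deficiency at most $2h/J+\Delta$ given $Z$ and $X_i\bmod H_Z$. This deficiency is at least $\gamma\,\mathbb E\log[H:H_Z]$. So for some $a$,
$$\mathrm{Ent}(aX)\ge h-O\big(q^3h/(\gamma J)\big).$$

It remains to remove the weights $a_i\in\{0,\dots,q-1\}$. Let $\varphi(u)$ be the entropy of a sum of $u$ of the $X_i$, which is well defined by symmetry. Choose $u<J^3$ with $\varphi(u+1)-\varphi(u)\le h/J^3$. Take $\sum a_i\le qJ^2$ disjoint sets of $u$ new coordinates, with sums $S_b$, and let $S=\sum S_b$. For suitable indices $i(b)$ we have $S+aX=\sum_b(S_b+X_{i(b)})$.

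All the coordinates used have joint deficiency $\tau=O(qh/J)$, by superadditivity and symmetry. Hence
$$\mathrm{Ent}(aX)-\tau\le\mathrm{Ent}(S+aX)\le\mathrm{Ent}(S)+I\big(X;(S_b+X_{i(b)})_b\big)\le\mathrm{Ent}(S)+qh/J+\tau.$$
So $\mathrm{Ent}(S)\ge h-\eta\ell$, and $(\dagger)$ finishes the argument.]

Call sets of nodes $(U,W)$ a *$(q,R)$-pair* if there are maps $g:U\to\mathbb F_q^D$ and $g':W\to\mathbb F_q^D$, with $D\le R\ell$, for which at most $\nu|U||W|$ pairs are faulty. Here $(u,w)$ is *faulty* if $u=w$ or $A(u,w)\ne\langle g(u),g'(w)\rangle$ in $\mathbb F_q$.

$(*)_6$ If $q\ge3$ and $R$ is moderate, there is no $(q,R)$-pair with both sides of size at least $n^{1-\delta}$.

[Why? Delete from $U$ the nodes in more than $2\nu|W|$ faulty pairs, and apply $(*)_5$ with $\eta=\delta/2$. Half of the $w\in W$ are in at most $4\nu|U'|$ faulty pairs with $U'$. Each such $w$ defines a character $\chi$ of $H$. As $A$ takes only the values 0 and 1, we have $|\hat\lambda(\chi)|\ge\cos(\pi/q)-o(1)\ge1/3$. There are at most $9^tn^{\delta/2}$ such characters. So a large set of $w$ share one, contradicting $(*)_2$.]

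There are now two cases.

**Case 1.** Some set $V_0$ of at least $n^{1-\delta/2}$ nodes contains no $(2,K^3)$-pair with both sides of size at least $n^{-\varepsilon}|V_0|$.

**Case 2.** Every such set contains such a pair.

In each case we find a regular induced subgraph of order $k$.

### Stage C: the available adjacency patterns in Case 1

$(*)_7$ There are $V\subseteq V_0$ with $|V|\ge n^{-\varepsilon/2}|V_0|$ and $p$ such that all degrees in $V$ are $(p+O(\ell^{-0.45}))|V|$.

[Why? Let $\tau=\ell^{-0.9}$. Choose $V_1\subseteq V_0$, of edge density $p$, maximizing $p+\tau\ln|V_1|$. Then $|V_1|\ge e^{-1/\tau}|V_0|$. Deleting a node does not increase the expression, so all degrees are at least $(p-\tau)(|V_1|-1)$. Thus at most a fraction $\sqrt\tau$ of the degrees exceed $(p+\sqrt\tau)(|V_1|-1)$. Delete those nodes.]

By $(*)_1$, $\min(p,1-p)\ge(1-o(1))\rho$. All families in Stages C and D are over $V$. The following numbers, and their reciprocals, are moderate.

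Let $r=2K^2$, $u_0=100r/(\delta\rho)$ and $s_0=u_0(1+6r/\delta)$.

Let $t\ge3s_0$ be large enough for $(*)_8$.

Let $u=t^9$, $\kappa=\delta/(40t)$, $z=\rho/1000$ and $s=4K^2u/(z\kappa)$.

$(*)_8$ If $F,F'\subseteq V^t$ have density at least $n^{-r}$ and $q\le s_0^2$ is prime, then $e(Y,Y')\bmod q$ is not constant on almost all of $F\times F'$.

[Why? Otherwise apply $(*)_4$ to $F'$, with $\Omega=F$ and $B(Y,y)=e(Y,y)$, to get $W$ and $w_1,\dots,w_D$. For at least half of the $Y\in F$, the resulting identities hold for almost all $w\in W$. Classify these $Y$ by the residues of the $e(Y,w_i)$. The largest class has density at least $n^{-8q^2r}$, and on it $e(Y,w)\bmod q$ almost always equals a function of $w$.

Apply $(*)_4$ to this class, with $\Omega=W$ and $B=A$. We get a $(q,56q^3r)$-pair with sides of density at least $n^{-\varepsilon/2}$ in $V$. This contradicts Case 1 if $q=2$, and $(*)_6$ otherwise.]

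For a real matrix $w$, put $\Sigma_w(Y,Y')=\sum w_{ij}A(y_i,y'_j)$.

$(*)_9$ Let $F,F'$ have moderate lengths $a,b\ge u_0$, densities at least $n^{-4r}$, and $u_0$-marginals at most $n^{\delta/4}$. For every $w$, a fair fraction of the pairs satisfy $\Sigma_w\ge p\sum w_{ij}+\frac\rho2\sum|w_{ij}|$.

[Why? Order the rows by decreasing $\sum_j|w_{ij}|$. Call $i$ *free* for $Y$ if the probability of $y_i$, given the earlier entries, is at most $n^{\delta/2}/|V|$. For at least half of the $Y$, all these conditional probabilities are at least $1/(2a|V|)$. Multiplying them shows that such a $Y$ has at most $9r/\delta$ non-free indices, and none among the first $u_0$.

Pass to a fair fraction $F_0$ with the same free indices. Define $F'_0$ in the same way from the columns. The non-free rows and columns carry at most a fraction $\rho/4$ of $\sum|w_{ij}|$. So it suffices to obtain, for a fair fraction of the pairs, any prescribed pattern on the free rows and columns.

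Let $F''$ be a fair fraction of $F_0'$, and prescribe a pattern on the free columns. We claim that the set $W$ of nodes having this pattern with less than a fraction $\rho^b/2$ of $F''$ has density below $n^{-3\delta/4}$. Suppose not, and expose $Y'\in F'$ entry by entry. By $(*)_1$, except with probability $b2^bn^{-\delta/2}$, every free entry splits all the cells into which the earlier free entries cut $W$. Then the pattern occurs on a fraction at least $\rho^b$ of $W$. Averaging over $F''$ gives a contradiction.

Now expose $Y\in F$. Starting from $F''=F'_0$, at each free entry shrink $F''$ to the tuples having the prescribed pattern with that entry. Except with probability $an^{-\delta/4}$, no free entry falls in the current set $W$.]

Call a function on $F\times F'$ *$\beta$-constant* if for almost all pairs it is within $\beta$ of one number. We use the same term modulo 1.

If $\Sigma_w$ is $\beta$-constant, we may *restrict* it to any sets of rows and columns, losing at most a factor $n$ in each density. To do so, fix the other entries as in a random pair of tuples. Then pass to fair fractions on which the terms involving a fixed entry are constant.

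$(*)_{10}$ (a) If $F,F'\subseteq V^{s_0}$ have density at least $n^{-r}$ and $\Sigma_w$ is $\beta$-constant, then some $|w_{ij}|\le2K\beta$.

(b) If $F,F'\subseteq V^t$ have density at least $n^{1-r}$, $\beta\le t^{-4}$, and $\gamma e(Y,Y')$ is $\beta$-constant mod 1, then $\|\gamma\|\le2\beta$.

[Why? (a) Keep the $Y$ for which the relation holds for almost all $Y'$. While the $u_0$-marginals exceed $n^{\delta/5}$, fix the offending values. Each step multiplies the density by at least $n^{\delta/5}$, so at least $u_0$ coordinates survive. Then treat $F'$ in the same way, against the new $F$. Pass to fair fractions on which the terms with a fixed entry are constant, and apply $(*)_9$ to $w$ and $-w$.

(b) Restrict to $s_0$ rows and columns. By (a), the pairs satisfying the relation give at least two values of $e$. So $\|g\gamma\|\le2\beta$ for some $1\le g\le s_0^2$, and $\gamma$ is within $2\beta$ of some $j/g$. On the original families $(j/g)e$ is $3t^{-2}$-constant mod 1, hence constant mod 1 for almost all pairs. By $(*)_8$, $j/g$ is an integer.]

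A family is *$x$-spread* if its length is between $s/2$ and $s$, its density is at least $n^{-K^2-x}$, and its $u$-marginals are at most $n^x$. A subfamily of relative size $n^{-y}$ is then $(x+y)$-spread.

$(*)_{11}$ Let $F,F'$ be $4\kappa$-spread and $w_{ij}=\theta_i+\varphi_j$. If $\Sigma_w$ is $\beta$-constant mod 1, then all $\|w_{ij}\|\le s^2\beta$.

[Why? Assume $\beta\le s^{-2}$. We may add a constant to $\theta$ and subtract it from $\varphi$.

Cut $\mathbb R/\mathbb Z$ into $t^7$ equal arcs. All but $t^8$ of the $\theta_i$ lie in arcs containing at least $t$ of them, and likewise for $\varphi$. Restrict to $t$ rows from one such arc and $t$ columns from another. By $(*)_{10}$(b), these entries satisfy $\|w_{ij}\|\le6t^{-5}$. So we may assume that all but $t^8$ of the $\theta_i$, and of the $\varphi_j$, are reals of size at most $12t^{-5}$.

On any $s_0$ of these rows and columns the relation holds over $\mathbb R$, so one of the entries is at most $2K\beta$ in size. Apply this to the $s_0$ largest values of $\theta$ and of $\varphi$, and then to the $s_0$ smallest. After another shift, $|\theta_i|,|\varphi_j|\le4K\beta$ outside index sets $T,T'$ of size at most $u$.

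Take a set $J$ of $t$ columns outside $T'$, and fix the other entries of $Y'$ as in a restriction. On a fair fraction of $F$, the sum $\sum_{i\in T}\theta_ie(y_i,Y'_J)$ is $9Kst\beta$-constant mod 1. By spreadness, the values of $(y_i)_{i\in T}$ for which the relation holds for almost all $Y'_J$ have density at least $n^{-5\kappa}$.

Given $i\in T$, fix the other entries in $T$ so that $y_i$ still ranges over a set $W$ of that density. On a fair fraction of the $Y'_J$, the term $\theta_ie(y_i,Y'_J)$ alone is then $9Kst\beta$-constant mod 1. Applying $(*)_{10}$(b) with the family $W^t$ gives $\|\theta_i\|\le18Kst^2\beta$. The indices in $T'$ are treated symmetrically.]

Given a tuple $Y$ and a family $F$, a 0–1 matrix is *likely* if it is the adjacency pattern between $Y$ and at least a fraction $\xi$ of $F$. We call $Y$ *good* for $F$ if:

(i) the convex hull of the likely patterns contains every matrix with entries within $\rho/4$ of $p$;

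(ii) whenever $w_{ij}=\theta_i$, there are likely $P,P'$ with $\|\sum w_{ij}(P_{ij}-P'_{ij})\|\ge s^{-3}\max\|w_{ij}\|$.

A concatenation $Y_1\cdots Y_h$ is *very good* if moreover (ii) holds for every $w$ that has the form $\theta_i+\varphi^{(b)}_j$ on the rows of each $Y_b$.

$(*)_{12}$ Let $h\le4$, and let $F_1,\dots,F_h,F$ be $2\kappa$-spread. All but a fraction $n^{-\kappa}$ of $F_1\times\dots\times F_h$ is very good for $F$. All but a fraction $n^{-\kappa}$ of the single nodes of $V$ are good for $F$.

[Why? If (i) fails, some $w$ with $\sum|w_{ij}|=1$ has $\sum w_{ij}(P_{ij}-p)<\rho/4$ for all likely $P$. If the extended (ii) fails, an integer multiple of $w$ has $\max\|w_{ij}\|\ge1/4$, and its values on the likely patterns are within $s^{-3}/2$ of a constant mod 1.

Round these witnesses to multiples of $s^{-6}$. Then a fair fraction of the failing tuples share a witness. For each tuple, almost all of $F$ gives a likely pattern. So a witness of the first kind contradicts $(*)_9$. For the second kind, fix all the $Y_b$ except one containing a large weight, and make their patterns with $F$ constant. This contradicts $(*)_{11}$.

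For single nodes take $F_1=V^s$, and note that the first entry of a good tuple is good.]

$(*)_{13}$ Let $S\ge m$ be a sufficiently large integer and $h=S^{16}$. Suppose that $v_1,\dots,v_h\in\mathbb Z^m$ are chosen in turn, $v_j$ from a set $D_j\subseteq[-S,S]^m$ that may depend on the earlier choices. Suppose that always $\max_{v\in D_j}\|\theta\cdot v\|\ge\|\theta\|/S$ for all $\theta$. Then the choices can be made so that every integer vector within $S$ of $\frac12\sum v_j$ is a subset sum of the $v_j$.

[Why? A maximal subset of $D_j$ with distinct subset sums has at most $S^2$ elements, and it generates $D_j$ with coefficients $0,\pm1$. Choose $v_j$ uniformly from it. Then $\mathbb E\|\theta\cdot v_j\|^2\ge\|\theta\|^2/S^8$, given the past. The fraction of subsets with sum $x$ is
$$\int_{[-1/2,1/2]^m}\cos\Big(2\pi\theta\cdot\big(x-\tfrac12\textstyle\sum v_j\big)\Big)\prod_j\cos(\pi\theta\cdot v_j)\,d\theta.$$
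Let $\tau=1/(10S^2)$. On $\|\theta\|\le\tau$ the integrand is positive, and this region contributes at least $(\tau/h)^m$. Outside it, the integral of $\prod_j|\cos(\pi\theta\cdot v_j)|$ has expectation at most $\exp(-h\tau^2/S^8)$, which is smaller.]

$(*)_{14}$ There is a moderate $C$ with the following property. Let $Y$ have length at most $4s$ and be good for $N\ge C$ families, each of length at most $s$. Let $Q_1,\dots,Q_N$ be real matrices of the corresponding shapes, with entries within $\rho/5$ of $p$ and with integer total row sums. Then there are random likely patterns $P_1,\dots,P_N$ that always have these total row sums, such that $\mathbb EP_j$ is within $C/N$ of $Q_j$.

[Why? Reserve a random set of $S^{16}$ indices, where $S=s^3$. Apply $(*)_{13}$ to the differences between row sums of likely patterns. The reserved indices can then supply any integer vector within $S$ of a certain point.

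Change the other $Q_j$ by $K^{O(1)}/N$ so that their row sums and this point add up to the target. By (i), write each of them as a convex combination of likely patterns. The systems of coefficients with these total row sums form a polytope, and at each of its vertices at most $4s$ indices have fractional coefficients. Choose a random vertex with the right mean, and round those indices without bias. This moves the row sums by at most $4s^2$, which the reserved indices correct.]

### Stage D: the construction in Case 1

Let $d=2\lfloor pk/2\rfloor$. We build a $d$-regular subgraph in four steps.

**Step 1: units.** Let $N=\lfloor\ell^{0.2}\rfloor\lfloor\ell^{0.7}\rfloor$. Choose $k$ independent uniform nodes of $V$. Arrange them as $N$ tuples $Y^0_j$ of length $s$ and a remainder $X$. Divide $X$ into $\lfloor\ell^{0.2}\rfloor$ nearly equal blocks, and assign $\lfloor\ell^{0.7}\rfloor$ tuples to each block. Let $B_j$ be the block of $Y_j^0$.

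With probability $1-o(1)$ the nodes are distinct. By $(*)_7$ and Chernoff's bound, each also has $p|U|\pm\ell^{0.6}$ neighbours in $U$, whenever $U$ is $X$, or $X$ minus a block, or the union of the tuples not assigned to a given block.

Fix $j$. Classify the tuples $Y\in V^s$ by three pieces of data:

- the number $e(x,Y)$ for each $x\in X\setminus B_j$;
- the number of neighbours of each entry in $X\setminus B_j$;
- the labelled graph on $Y$.

There are at most $n^{K^2-2}$ classes. Let $\varphi(Y,T)$ be the density, in $V^{s-|T|}$, of the tuples in the class of $Y$ that agree with $Y$ on $T$. Let $T(Y)$ maximize $\varphi(Y,T)n^{-\kappa|T|/(2u)}$, and put $T=T(Y^0_j)$. The entries of $Y_j^0$ in $T$ form its *kernel*. Let $F_j$ consist of the tuples $Y$ of the same class that agree with $Y_j^0$ on $T$ and have $T(Y)=T$, with the kernel omitted.

Except with probability $1/n$, we have $\varphi(Y_j^0,\emptyset)\ge n^{1-K^2}$, and then $|T|\le zs/2$. Except with probability $2^sn^{-\kappa/2}$, the condition $T(Y)=T$ retains a fraction at least $n^{-\kappa/2}$. By the maximality of $T(Y)$, the family $F_j$ is then $\kappa$-spread.

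We call $j$ a *unit*, and the coordinates of $F_j$ its *positions*. Our subgraph will consist of $X$, the kernels, and one member of each $F_j$. To *impose* a pattern is to shrink $F_j$ to the members having that pattern.

In total each family will retain a fraction at least $2^{-\ell^{0.97}}$, so it stays $2\kappa$-spread. In particular, almost all its members have distinct entries that avoid the nodes used so far. We only choose such members.

**Step 2: the degrees of $X$ and the kernels.** Let $R_j$ consist of $B_j$ and the entries of the other tuples $Y_i^0$. A node $v\in R_j$ is independent of $F_j$ and of the rest of $R_j$. Imposing patterns with nodes of $R_j\setminus\{v\}$ gives at most $2^{\ell^{0.91}}$ subfamilies of $F_j$. So by $(*)_{12}$ we may assume, for all $j$ and $v$, that $v$ is good for each of these subfamilies that is $2\kappa$-spread.

Treat the nodes of $X$ and the kernels one at a time. For a node of $X$, use the units assigned to its block. For a kernel node, use all units but its own. Every other contribution to its degree is already determined. The number of neighbours it lacks, divided by the number of positions used, is within $2z$ of $p$. By $(*)_{14}$, impose likely patterns that make its degree exactly $d$.

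The *need* of a position is $d$ minus its number of neighbours among the nodes already chosen and in its own unit. This does not depend on the member of $F_j$. Each need is now within $(z/2+o(z))Ns$ of $p$ times the total number of positions.

**Step 3: switches.** Let $L$ be a sufficiently high fixed power of $Cs$. Set aside three groups of $L$ units, called *sinks*. We shall build a moderate number of *switches*, each from two further units.

A switch offers two choices $Y=Y_1Y_2$ and $Y'=Y_1'Y_2'$ for its two units. Under either choice its own nodes get degree $d$. Changing from $Y$ to $Y'$ alters only the degrees at the sink positions, by a vector $v$.

Take two units, with product family $\mathcal F$. Let $b$ be the nearest integer to $p$ times the number of sink positions. By $(*)_{12}$ and $(*)_{14}$, most $Y\in\mathcal F$ have likely patterns with the other remaining non-sink units that supply, at each position, its need minus $b$. Fix the most popular system of patterns. For a random $Y\in\mathcal F$ and a random choice $Z$ of members of those units, this system occurs with probability at least $\alpha=2^{-\ell^{0.96}}$.

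Let $\mathcal F_Z$ be the set of $Y$ having these patterns with $Z$. It is again a product of two families. Call $(Y,Y')$ *thin* if both lie in $\mathcal F_Z$ for less than a fraction $\alpha^3$ of the $Z$. The expected relative size of $\mathcal F_Z^2$ in $\mathcal F^2$ is at least $\alpha^2$, and that of its set of thin pairs is at most $\alpha^3$. So fix $Z$ such that $\mathcal F_Z$ has relative size at least $\alpha/2$ and at most a fraction $2\alpha$ of its pairs are thin.

By $(*)_{12}$, almost all pairs in $\mathcal F_Z^2$ are *admissible*: they are not thin, their entries are new and distinct, and $Y_1Y_2Y_1'Y_2'$ is very good for every sink.

To form a switch, take an admissible pair and do the following.

- On the non-sink units, impose the fixed system of patterns with both $Y$ and $Y'$.
- On the sinks, impose likely patterns with $YY'$ such that every entry gets $b$ neighbours in total from the sinks and from the other half of its own choice.

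Let $D$ be the set of vectors $v$ obtainable in this way. The sum of the entries of $v$ is $2\big(e(Y_1,Y_2)-e(Y'_1,Y'_2)\big)$, which is even.

$(*)_{15}$ If $\|\theta\cdot v\|\le\beta$ for all $v\in D$, then $\|\theta_i+\theta_j\|\le(Ls)^{O(1)}\beta$ for all sink positions $i,j$, equal or not.

[Why? Write $\approx$ for equality mod 1 up to $(Ls)^{O(1)}\beta$. Fix an admissible pair. Write the required vector of row sums as $b_1+b_2+b_3$, where $b_g$ is an integer vector within $2s$ of $p$ times the number of positions in group $g$.

By $(*)_{14}$, group $g$ can supply $b_g+x$ for each integer vector $x$ with entries at most $3s$ in size. Its contribution $G_g(x)$ to $\theta\cdot v$ depends only on $x$, up to $\approx$, because the other groups can complete it. Also $G_1(x)+G_2(y)+G_3(-x-y)\approx0$. Hence $G_1(x+e_i)-G_1(x)\approx G_2(0)-G_2(-e_i)$. So for some $\psi$ we have $G_1(x)\approx G_1(0)+\psi\cdot x$ whenever $x$ has entries at most $s$ in size.

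Take a sink outside group 1, and let the other sinks of groups 2 and 3 supply $b_2+b_3$. Any likely pattern $P$ on this sink can be compensated by group 1. So the contribution of $P$ to $\theta\cdot v$, minus $\psi\cdot(\text{row sums of }P)$, is constant up to $\approx$. Since $YY'$ is very good, $\theta_i\approx-\psi_1$ at every position of this sink.

Exchanging the roles of the groups, all $\theta_i\approx\gamma$ for one $\gamma$. Therefore $2\gamma e(Y_1,Y_2)\approx2\gamma e(Y_1',Y_2')$ for every admissible pair. Fix a typical $Y'$ and apply $(*)_{11}$ to get $2\gamma\approx0$.]

The integer vectors on the sink positions with even sum form a lattice with basis $e_1+e_i$. In this basis, $(*)_{15}$ gives the hypothesis of $(*)_{13}$ with $S=(Ls)^{O(1)}$. So we can build moderately many switches $v_1,\dots,v_h$ such that every integer vector with even sum within $3Ls$ of $\bar v=\frac12\sum v_j$ is a subset sum. For now give each switch its first choice.

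**Step 4: the remaining units.** A *plan* assigns real weights to the pairs of positions in distinct remaining units. The weights at each position must add up to its need, less the entry of $\bar v$ at a sink position.

Suppose $N'\ge3L$ units remain, of lengths $s_i$. Given any vector $x$ on the positions, with sum $X_i$ on unit $i$, put
$$w_{ij}=\frac{X_i+X_j}{N'-2}-\frac{\sum_lX_l}{(N'-1)(N'-2)}.$$
For $a$ in unit $i$ and $b$ in unit $j\ne i$, put
$$\Delta_{ab}(x)=\frac{w_{ij}}{s_is_j}+\frac{x_a-X_i/s_i}{(N'-1)s_j}+\frac{x_b-X_j/s_j}{(N'-1)s_i}.$$
Then $\Delta$ is linear, $\sum_b\Delta_{ab}(x)=x_a$, and $|\Delta_{ab}(x)|\le30\max|x|/(N's)$. Step 3 changed the needs only moderately, so there is a plan with all weights within $30z$ of $p$.

Number the units with the sinks first, and treat the non-sinks in decreasing order. Choose a member of the current family that is good for all the other remaining families. Impose the random patterns of $(*)_{14}$, with the $Q_j$ taken from the plan. This gives the chosen nodes degree exactly $d$. Repair the plan by applying $\Delta$ to the errors in the column sums.

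With $N'$ units left, a weight changes by $O(1/N')$, and the conditional mean of the change is $O(C/N'^2)$. A weight between units $i$ and $j$ changes only while $N'\ge\max(i,j,L)$. Stop the process if some weight moves by more than $z$ from its initial value. By Azuma's inequality this has probability at most
$$\sum_{i,j}2s^2\exp\big(-\Omega(z^2\max(i,j,L))\big)<1.$$
So we can reach the point where only the sinks remain.

Choose members of the sinks, with new and distinct entries. Every non-sink node has degree $d$. The degrees still lacking at the sinks form a vector within $3Ls$ of $\bar v$, and its sum is even because $d$ is even. Changing a suitable set of switches supplies exactly this vector. This finishes Case 1.

### Stage E: blocks and parities in Case 2

We choose new constants. In $(*)_5$ take $q=2$ and $R=K^4$.

Let $t_1$ be the value of $t$ for $\eta=\delta/2$, and let $c_1=\delta/(8t_1)$.

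Let $\eta=c_1/100$, let $t$ be the value for this $\eta$, and let $j_0=\lceil5K^4/c_1\rceil$.

Let $M\equiv1\pmod4$ be moderate and so large that $(2/\rho)^{(k/M+4)tj_0}\le n^\eta$.

Write $k=m_1+\dots+m_M$ with $m_i\in\{m,m+4\}$ and $m\equiv k\pmod4$. Our subgraph will have $M$ blocks. Block $i$ will be edgeless if $m_i=m$, and a cycle if $m_i=m+4$. It suffices to make each node adjacent to exactly half of the nodes outside its block, for then all degrees are $(k-m)/2$.

We build the first $M$ leaves of a binary tree of depth $\lceil\log M\rceil\le K$, from left to right. The root carries all the nodes of $G$. Leaf $i$ will receive a set $V_i$ and a distribution $\mu_i$ on $V_i^{m_i}$.

*At an inner vertex,* take a pair $(U,W)$ in its set, as given by Case 2. Delete from $U$ the nodes in more than $2\nu|W|$ faulty pairs, and build the left subtree in what remains. Each of its leaves gives two distributions on $U$: the uniform one on $V_i$, and the law of a random entry of a $\mu_i$-tuple. Delete from $W$ the nodes that form a faulty pair with probability above $8M\nu$ under one of these distributions. At least half of $W$ remains, and we build the right subtree there. All sets met in this way have at least $n^{1-\delta/4}$ nodes.

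*At leaf $i$,* let $g_i$ be the concatenation of the maps supplied by its ancestors. Apply $(*)_5$ to $g_i$, obtaining $V_i$ and $H_i$. Let $\mu_i$ be uniform on those labelled induced copies of the $i$-th block in $V_i$ in which, for every $j$, any $j$ entries cut $V_i$ into $2^j$ cells, each of relative size at least $\rho^j$.

For $x\in V_i$ and $y\in V_l$ with $i\ne l$, the last common ancestor supplies a bilinear expression $\langle g_i(x),g_l(y)\rangle$ over $\mathbb F_2$. Call $x,y$ *linked* if it equals 1. Unless the pair is faulty, $x,y$ are distinct, and they are linked exactly when they are adjacent. Under $\prod\mu_i$ the expected number of faulty pairs between blocks is at most $8M\nu k^2$.

$(*)_{16}$ (a) Under $\mu_i$, given the other entries, the law of any $j$ entries is at most $n^{\eta j/t}$ times the uniform law on $V_i^j$.

(b) For an invertible $j\times j$ matrix $\Gamma$ over $\mathbb F_2$, the kernel $(-1)^{\sum\Gamma_{ab}\langle g_i(x_a),g_l(y_b)\rangle}$ on $V_i^j\times V_l^j$ has $L^2$ operator norm at most $n^{-c_1j}$, for the uniform probability measures.

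[Why? (a) A partial copy with the cell property is extended by any new node in the right cell that splits all of at most $3^{m_i}$ cells. By $(*)_1$ there are at least $\rho^{m_i}|V_i|/2$ such nodes.

(b) Say $i<l$. Each $y\in V_l$ defines a character $\chi_y$ of $H_i$. By $(*)_2$, each character arises from at most a fraction $n^{-\delta}$ of $V_l$. The fourth power of the norm is at most $\mathbb E\prod_a|\hat\lambda(\psi_a)|^2$, where $\psi_a=\sum_b\Gamma_{ab}(\chi_{y_b}+\chi_{y_b'})$ for independent $y_b,y'_b$. The tuple $(\psi_a)$ takes each value with probability at most $n^{-\delta j}$. By Hölder's inequality and $(*)_5$, the expectation is at most $(n^{-\delta j}n^{\delta j/2})^{1/t_1}$.]

By the case $j=1$, for any $i\ne l$ the nodes of $V_i$ that define a given character of $H_l$ form a fraction at most $n^{-2c_1}$.

$(*)_{17}$ There are distributions $\mu_i''$ such that, under their product:

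(a) the sum $\sigma_i$ of $g_i$ over block $i$ is constant;

(b) each node has an even number of links, and the total number of links is congruent to $e_0=\sum_im_i(k-m_i)/4$ modulo 2;

(c) $\mu_i''\le n^{K^4+1}\mu_i$, and after omitting any $t$ coordinates the marginal of $\mu_i''$ is at most $n^{4\eta}$ times that of $\mu_i$;

(d) a faulty pair occurs with probability at most $\sqrt\nu$.

[Why? Sample $\sigma_1,\dots,\sigma_M$ according to $\prod\mu_i$. By $(*)_5$ and $(*)_{16}$(a), even given all but $t$ entries, $\sigma_i$ takes each value with probability at most $n^{2\eta}/|H_i|$. Except with probability $n^{-\eta}$, the value obtained has probability at least $n^{-\eta}/|H_i|$. We consider only such values. Let $\mu_i'$ be $\mu_i$ conditioned on $\sigma_i$. Its marginals omitting $t$ coordinates are at most $n^{3\eta}$ times those of $\mu_i$.

We require $\langle\sigma_i,\sigma_l\rangle=e_0\bmod2$ for the three pairs in $\{1,2,3\}$, and $\langle\sigma_i,\sigma_l\rangle=0$ for all other pairs. Every non-empty sum of these bits has bias at most $n^{\eta-c_1}$: condition on all but one entry in each of two blocks, and use $(*)_{16}$. So the requirement holds with probability at least $2^{-M^2}$.

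Put $\tau_i(x)=\sum_{l\ne i}\langle g_i(x),\sigma_l\rangle$. Let $\mu_i''$ be $\mu_i'$ conditioned on the event $E_i$ that $\tau_i$ vanishes at every entry. This gives (a) and (b), provided $E_i$ can occur. Its indicator is
$$2^{-m_i}\sum_T(-1)^{\sum_{a\in T}\tau_i(x_a)}.$$

Fix a coordinate $a_0$. Let $T$ be such that both $T$ and its complement have an element other than $a_0$. Let $b_T$ be the mean absolute value, under $\mu_i'$, of the expectation of the $T$-th sign given $x_{a_0}$. Complementing $T$ does not change $b_T$, so assume that $T\cup\{a_0\}$ omits $t$ coordinates.

Pick $a\in T\setminus\{a_0\}$ and $l\ne i$, and condition on the other entries in $T\cup\{a_0\}$. Then $b_T$ is at most an average of terms
$$\big|\mathbb E_{x\in V_i}\,\psi(x)(-1)^{\langle g_i(x),\sigma_l\rangle}\big|,$$
where $|\psi|\le n^{4\eta}$ and $\psi$ does not depend on $\sigma_l$. If $\sigma_l$ were uniform on its coset of $H_l$, such a term would have mean square at most $n^{8\eta-2c_1}$. Hence $\mathbb Eb_T\le n^{6\eta-c_1}$. Except with probability $n^{-\eta}$, the sum of all the $b_T$, over all $i$ and $a_0$, is at most $n^{-c_1/2}$.

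The empty and the full set $T$ each contribute 1, by our requirement. Every other $T$ is covered by some $a_0$. So $\mu_i'(E_i)=(2+o(1))2^{-m_i}$, which gives (c).

For a given $a_0$, only four sets $T$ are not covered. So the law of $x_{a_0}$ under $\mu_i''$ is at most three times its law under $\mu_i'$, plus a measure of mass $n^{-c_1/2}$. The average of $\prod\mu_i'$ over all the $\sigma_i$ is $\prod\mu_i$. Markov's inequality therefore gives (d), except with probability $\nu^{1/3}$. All the exceptional probabilities together are $o(2^{-M^2})$.]

From now on the blocks have these laws. For positions $a,b$ in different blocks, let $\epsilon_{ab}=-1$ if $x_a,x_b$ are linked, and $\epsilon_{ab}=1$ otherwise. For a set $\Gamma$ of such pairs, let $\epsilon^\Gamma=\prod_{ab\in\Gamma}\epsilon_{ab}$. Between two blocks we view $\Gamma$ as a matrix over $\mathbb F_2$.

$(*)_{18}$ Fix the entries outside blocks $i$ and $l$. Let $J$ be a set of at most $\sqrt k$ positions. Let $\Gamma$ have rank $j$, with rows the positions of block $i$ outside $J$ and columns those of block $l$ outside $J$. Let $\phi$ and $\phi'$ be functions of block $i$ and of block $l$ respectively, bounded by 1, each of which may also depend on the entries in $J$. Then $|\mathbb E\,\phi\phi'\epsilon^\Gamma|$ is at most

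(a) $n^{-c_1j/2}$, if $j>j_0$;

(b) $n^{-c_1/2}$, if $\Gamma$ has $t$ zero rows and a non-constant row.

[Why? (a) Pass to $\mu_i\times\mu_l$ at the cost of $n^{2K^4+2}$. Condition on everything outside an invertible $j\times j$ submatrix, and use $(*)_{16}$.

(b) Sum out the entries of the $t$ zero rows, and pass to the marginal of $\mu_i$ at the cost of $n^{4\eta}$. Fix the rest of block $i$, except the entry $x_a$ of the non-constant row. Since $\sigma_l$ is constant, complementing this row only multiplies by a function of $x_a$ and the entries in $J$. So assume the row has $t$ zeros, and sum out those entries in the same way. Now fix everything except $x_a$ and one $x_b$ with $\Gamma_{ab}=1$. By $(*)_{16}$ the total is at most $n^{9\eta-c_1}$.]

There are at most $2^{2(m+4)j}$ matrices of rank at most $j$. So at most $n^{2\eta}$ matrices have rank at most $j_0$, and the bounds in (a) for all the others add up to $o(1)$.

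### Stage F: the count in Case 2

Let $S_a=\sum_b\epsilon_{ab}$. We want $S=0$ with no faulty pair. By $(*)_{17}$(b), every $S_a$ is divisible by 4 and $\sum S_a$ is divisible by 8.

Let $w$ be either the constant 1 or the indicator that a given pair $a_*b_*$ is faulty. Then
$$\mathbb E\,w1_{S=0}=(2/\pi)^k\int_{[-\pi/4,\pi/4]^k}F_w(\theta)\,d\theta,$$
where
$$F_w(\theta)=\mathbb E\,w\prod_{ab}\big(\cos(\theta_a+\theta_b)+\mathrm i\,\epsilon_{ab}\sin(\theta_a+\theta_b)\big).$$
Here $ab$ runs over the pairs in different blocks. The function $F_w$ has period $\pi/2$ in each coordinate, and is unchanged when $\pi/4$ is added to all coordinates. Let
$$\mathcal I=\int_{[-k^{-0.1},k^{-0.1}]^k}\prod_{ab}\cos(\theta_a+\theta_b)\,d\theta\ \ge\ k^{-k}.$$
We shall show that $\int F_1=(2+o(1))\mathcal I$, and that $\int F_w=o(\mathcal I/k^2)$ for each indicator $w$.

Write $[x]$ for the distance from $x$ to $\frac\pi2\mathbb Z$. Then $\max(|\cos x|,|\sin x|)\le e^{-[x]^2/2}$. Let $\Omega$ be the set of $\theta$ in the domain with $\sum\theta_a^2\le k^{0.02}$.

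$(*)_{19}$ $\int F_w=2\int_\Omega F_w+o(\mathcal I/k^2)$. Also, the points outside $\Omega$ contribute $o(\mathcal I)$ to $\mathcal I$.

[Why? Suppose $\sum_{ab}[\theta_a+\theta_b]^2>k^{1.01}$. Take the two blocks contributing most, and expand the factors between them that avoid $a_*,b_*$. Every coefficient is at most $\exp(2k-k^{1.01}/M^2)$. By $(*)_{18}$, $|F_w(\theta)|\le\exp(-k^{1.005})$. The product of cosines obeys the same bound.

Otherwise, averaging gives positions $a_1,a_2,a_3$ in three different blocks with
$$\sum_b[\theta_{a_i}+\theta_b]^2\le k^{0.01+o(1)},\qquad [\theta_{a_i}+\theta_{a_j}]^2\le k^{-0.99+o(1)}\quad(i\ne j).$$
The second condition gives $[2\theta_{a_i}]^2\le k^{-0.99+o(1)}$. After adding $\pi/4$ to all coordinates if necessary, all three $[\theta_{a_i}]^2$ obey this bound. The first condition then gives $\sum_b[\theta_b]^2\le k^{0.02}$.

Finally, the translate of $\Omega$ is disjoint from $\Omega$ and from the cube defining $\mathcal I$.]

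For $\theta\in\Omega$, let $J_0=\{a:|\theta_a|>k^{-0.1}\}$, so $|J_0|\le k^{0.22}$. Let $J=J_0$ if $w=1$, and $J=J_0\cup\{a_*,b_*\}$ otherwise. Let $\Psi$ be the product of the factors of $F_w$ for the pairs meeting $J$. Let $\Phi>0$ be the product of $\cos(\theta_a+\theta_b)$ over the other pairs.

$(*)_{20}$ $F_w=\Phi\cdot\big(\mathbb E\,w\Psi+O(e^{-k^{0.94}})\big)$, and $|\mathbb E\,w\Psi|\le\min\big(\mathbb Ew,\,e^{-|J_0|k^{0.7}}\big)$.

[Why? Expand the factors avoiding $J$. The coefficient of $\mathbb E\,w\Psi\epsilon^\Gamma$ is at most $\Phi(x/2)^{|\Gamma|}$ in size, where $x=6k^{-0.1}$. Let $j(\Gamma)$ be the largest rank of $\Gamma$ between two blocks.

Over a space of dimension at most $j$, the sum of $x^{|v|}$ is at most $(1+x)^j$. So, choosing $j$ spanning rows first, the sum of $x^{|\Gamma|}$ over $j(\Gamma)\le j$ is at most
$$\big(k(1+x)^{2k}\big)^{jM^2}\le e^{jk^{0.91}}.$$
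The terms with $\Gamma\ne\emptyset$ are now bounded as follows.

- If $j(\Gamma)>j_0$, use $(*)_{18}$(a).
- If $j(\Gamma)\le j_0$ and $|\Gamma|\ge k^{0.95}$, use the spare factor $2^{-|\Gamma|}$.
- Otherwise use $(*)_{18}$(b).

This proves the first claim.

For the second, assume $J_0\ne\emptyset$. Choose a block $i$ meeting $J_0$ in a set $J_1$ of size at least $|J_0|/M$, and another block $l$. Expand the factors between $J_1$ and the positions of block $l$ outside $J$. All but $4k^{0.22}$ positions have $|\theta_b|\le k^{-0.1}/2$. So every coefficient is at most $\exp(-|J_1|k^{0.8-o(1)})$.

Apply $(*)_{18}$ with $J\setminus J_1$ in place of $J$. Only $2^{|J_1|}$ of the matrices have all rows constant. The expectations belonging to the others add up to $o(1)$ in absolute value.]

Fix $J_0$, and replace the coordinates of $\theta$ in $J$ by arbitrary values in $[-1/k,1/k]$. The new point lies in the cube defining $\mathcal I$. The full product of cosines there is at least $\Phi\exp(-O(|J|k^{0.02}))$. So the integral of $\Phi$ over the points of $\Omega$ with this $J_0$ is at most $e^{|J|k^{0.03}}\mathcal I$.

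By $(*)_{20}$, the points with $|J_0|=j$ therefore contribute at most
$$k^je^{(j+2)k^{0.03}}\Big(\min\big(\mathbb Ew,\,e^{-jk^{0.7}}\big)+O(e^{-k^{0.94}})\Big)\,\mathcal I.$$
The sum over $1\le j\le k^{0.22}$ is $o(\mathcal I/k^2)$. For an indicator $w$, so is the term $j=0$, since $\mathbb Ew\le\sqrt\nu$. For $w=1$, the points with $J_0=\emptyset$ contribute $(1+o(1))\mathcal I$.

Thus $S=0$ has positive probability, and given $S=0$ the expected number of faulty pairs is $o(1)$. An outcome with $S=0$ and no faulty pair is a regular induced subgraph on exactly $k$ nodes.

Both cases contradict the choice of $G_0$. $\qquad\blacksquare$
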